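\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}

\title{Nearly Tight Upper Bounds for the Cop Number\\ against a Fast Robber}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that for every fixed $t$, a robber who moves along up to $t$ edges per turn can be caught by
$O(n^{(t+1)/(t+2)}\log^2 n)$ cops on any connected $n$-vertex graph.
For $t\geq 2$ the best previous upper bound, due to Frieze, Krivelevich, and Loh, was of the form $n^{1-o(1)}$.
Since Alon and Mehrabian showed that $\Omega(n^{t/(t+1)})$ cops may be needed, the exponent is now known to within $1/((t+1)(t+2))$.
Mehrabian conjectured that $t/(t+1)$ is the correct exponent, and we prove this for graphs of diameter $n^{o(1)}$.
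In contrast, we show that on strongly connected digraphs a robber of speed two can evade $\Omega(n/\log^2 n)$ cops.
\end{abstract}

\section{Introduction}
Cops and Robbers is a pursuit game on a finite connected graph $G$, going back to Nowakowski and Winkler~\cite{NW} and Quilliot~\cite{Q}.
First each cop chooses a vertex, and then the robber chooses one. Several cops may share a vertex, and all positions are visible to everyone.
In each round every cop stays put or moves to a neighbouring vertex, after which the robber moves along a cop-free path with at most $t$ edges (possibly none).
The cops win if one of them ever reaches the robber's vertex.
The positive integer $t$ is the robber's \emph{speed}. The classical game has $t=1$, and faster robbers were introduced by Fomin, Golovach, Kratochv\'{\i}l, Nisse, and Suchan~\cite{FGKNS}.
The \emph{cop number} $c_t(G)$ is the least number of cops that can force a win, and $f_t(n)$ is its maximum over connected $n$-vertex graphs.

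Meyniel conjectured that $f_1(n)=O(\sqrt n)$ (see Frankl~\cite{Frankl}).
For many years the best upper bound was $n2^{-(1-o(1))\sqrt{\log_2 n}}$~\cite{FKL,LP,SS}.
Very recently Erde~\cite{Erde} proved that $f_1(n)=O(n^{3/4}\log n)$, which settles the so-called weak Meyniel conjecture.
He reports that Geneson obtained essentially the same bound independently.

For a fast robber, Mehrabian~\cite{M} proved that $f_2(n)=\Omega(n^{2/3})$ and $f_4(n)=\Omega(n^{4/5})$, and conjectured that $f_t(n)=\Theta(n^{t/(t+1)})$ for every fixed $t$.
Alon and Mehrabian~\cite{AM} established the lower bound for all $t$.
To our knowledge, the best upper bound for $t\geq2$ is still that of Frieze, Krivelevich, and Loh~\cite{FKL}, namely
$n\alpha^{-(1-o(1))\sqrt{\log_\alpha n}}$ with $\alpha=1+1/t$.
This leaves open the possibility that $f_2(n)=n^{1-o(1)}$.
We prove that for every fixed $t\geq 1$,
\[
f_t(n)=O\bigl(n^{\frac{t+1}{t+2}}\log^2 n\bigr).
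\]
So, up to a polylogarithmic factor, the number of cops conjectured for speed $t+1$ is enough for speed $t$.
For example, $f_2(n)$ lies between $n^{2/3-o(1)}$ and $n^{3/4+o(1)}$.
The case $t=1$ lowers Erde's exponent from $3/4$ to $2/3$.
For graphs of diameter $n^{o(1)}$ we obtain the conjectured exponent $t/(t+1)$.

Our proof follows the framework of~\cite{Erde}.
There a single cop plays against a random robber of known distribution, and runs backwards along a forecast of her future walk. His chance of success is estimated by relative entropy, and a team of such cops is assembled greedily.
Each of Erde's cops fixes in advance the time at which he means to meet the robber. Carried over to speed $t$, this would give a success probability of order $n^{-t/(t+1)}$ and a final exponent of $1-1/(2t+2)$.
Our cop does not know when the meeting will take place. We erase the loops of the robber's walk, and let him imitate a whole stream of indistinguishable tokens moving backwards along the resulting path.
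In a game of $T$ rounds this raises the probability to order $(T/n)^{t/(t+1)}$.
The erased loops make the robber harder to predict, but they also waste her time, and in the range of $T$ that we need the second effect pays for the first.

Section~2 contains the upper bounds. In Section~3 we show that they fail for digraphs, where a cop cannot run backwards. Section~4 describes the gap that remains.

\section{The upper bounds}
Throughout this section $t$ is fixed, and implicit constants depend only on $t$.
Logarithms are natural, and terms of the form $0\log(\cdot)$ are zero.
In a \emph{walk}, consecutive vertices are equal or adjacent.
We use standard properties of entropy (see~\cite{CT}) and the log-sum inequality: for positive numbers $p_i,q_i$,
\[
\Bigl(\sum_i p_i\Bigr)\log\frac{\sum_i p_i}{\sum_i q_i}\leq\sum_i p_i\log\frac{p_i}{q_i}.
\]

Given a positive integer $T$, a \emph{route} is a walk $w=(w_0,w_1,\dots,w_{tT})$. It records the robber's first $T$ moves, with short moves padded by repeating a vertex.
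For $1\leq a\leq T$ let
\[
P_a=\{w_{t(a-1)},\dots,w_{ta}\}\qquad\text{and}\qquad h_a=(w_0,\dots,w_{ta})
\]
be the set of vertices she uses in round $a$ and the \emph{history} after that round.
Let $P_{T+1}=\{w_{tT}\}$, and let $h_0$ be the empty sequence.

A \emph{plan} assigns to each route a walk $(x_1,\dots,x_{T+1})$ in which $x_a$ depends only on $h_{a-1}$.
A cop follows the plan by starting at $x_1$ and occupying $x_a$ after his move in round $a$.
The plan \emph{stops} the route if $x_a\in P_a$ for some $a$.
If the robber is still free after the cops' move in round $T+1$, then her route is not stopped by any plan that a cop has followed.

\begin{lemma}\label{onecop}
Let $n\geq3$, $\rho$ and $T$ be positive integers with $\rho\log n\leq T\leq n^{1/(t+2)}$.
Let $G$ be a connected graph with at most $n$ vertices and radius at most $\rho$.
Then for every probability distribution on routes, some plan stops a random route with probability
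$\Omega\bigl((T/n)^{t/(t+1)}\bigr)$.
\end{lemma}

\begin{proof}
We first describe a set of tokens that move with knowledge of the whole route, and all of which meet the robber.
We then show that a cop, who knows only the history, can imitate one of them with reasonable probability.

Fix a route $w$, and erase its loops as follows.
Put $\sigma_0=-1$. As long as $\sigma_{j-1}<tT$, let $v_j=w_{\sigma_{j-1}+1}$, and let $\sigma_j$ be the last index $i$ with $w_i=v_j$.
This gives indices $0\leq\sigma_1<\dots<\sigma_L=tT$ and a path $v_1v_2\dots v_L$ with distinct vertices, ending at $y=w_{tT}$.
For $1\leq a\leq T+1$ let
\[
S_a=\{v_j:\sigma_j\geq t(a-1)\}.
\]
These sets are decreasing terminal segments of the path, with $|S_1|=L$ and $S_{T+1}=\{y\}$.
For $1\leq a\leq T$ let $u_a$ be the first vertex of $S_{a+1}$, and let $Z_a=(S_a\setminus S_{a+1})\cup\{u_a\}$. Then:
\begin{enumerate}
\item[(i)] every vertex of $Z_a$ belongs to $P_b$ for some $b\geq a$;
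\item[(ii)] $Z_a\subseteq\{w_0,\dots,w_{ta}\}$;
\item[(iii)] $|Z_a\setminus P_a|\leq1$ for each $a$, and $\sum_{a=1}^T|Z_a\setminus P_a|\leq tT+1-L$.
\end{enumerate}
Indeed, (i) holds because $Z_a\subseteq S_a$.
Next, $S_a\setminus S_{a+1}\subseteq P_a$, and if $u_a=v_j$ then $\sigma_{j-1}<ta\leq\sigma_j$.
Since $v_j=w_{\sigma_{j-1}+1}$, this proves (ii).
It also shows that $Z_a\setminus P_a\subseteq\{u_a\}$, and that $u_a=w_{ta}\in P_a$ whenever $ta\in\{\sigma_1,\dots,\sigma_L\}$.
Only $tT+1-L$ of the indices $0,\dots,tT$ lie outside the latter set, which proves (iii).

Let $o$ be a vertex within distance $\rho$ of all the others.
For each vertex $v$ fix, independently of the route, a walk $g_v(0),g_v(1),\dots$ with $g_v(0)=v$ and $g_v(i)=o$ for all $i\geq\rho$.
A \emph{state} is a pair consisting of a label and a vertex.
In round $a$, where $1\leq a\leq T+1$, there is one token in each of the following states:
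\begin{itemize}
\item label ``due in round $b$'' and vertex $g_y(b-a)$, for each $b$ with $a<b\leq T+1$;
\item label ``running'' and vertex $v$, for each $v\in S_a$;
\item label ``parked since round $b$'' and vertex $v$, for each $1\leq b<a$ and $v\in Z_b$.
\end{itemize}
Let $X_a$ be this set of states.
Between rounds $a$ and $a+1$ the tokens move as follows.
Parked tokens stay as they are.
The running tokens on $Z_a$ stay on their vertices and become parked since round $a$.
Every other running token moves from its vertex $v_j$ to $v_{j-1}$; these tokens then occupy $S_{a+1}\setminus\{y\}$.
The token due in round $b$ moves to $g_y(b-a-1)$. If $b=a+1$, then it has reached $y$ and becomes a running token.
This defines a bijection $\phi_a\colon X_a\to X_{a+1}$ that moves each token by at most one edge.
In particular, $|X_a|=L+T$ for all $a$.

Now let the route be random, and put $\lambda=\E L$ and $M=\lambda+T$. For a state $s$ define
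\[
\mu_a(s)=\Prob(s\in X_a\mid h_{a-1}),\qquad \mu'_a(s)=\Prob(s\in X_a\mid h_a),
\]
for $a\leq T+1$ and $a\leq T$, respectively.
With $\eta(z)=z\log(1/z)$, let
\begin{equation}\label{cost}
J=\sum_{a=1}^T\sum_s\E\bigl[\eta(\mu_a(s))-\eta(\mu'_a(s))\bigr].
\end{equation}
Informally, $J$ measures how much the robber's moves reveal about the current states of the tokens.

\medskip
\noindent\textbf{Claim 1.}
Some plan stops the route with probability at least $e^{-J/M}$.

\begin{proof}
We give a randomized strategy in which the cop keeps track of a state and stands on its vertex.
His state in round 1 is $s$ with probability $\mu_1(s)/M$.
Suppose that he is in state $s$ in round $a\leq T$, and then learns $h_a$.
If $\mu'_a(s)>0$, he passes to state $s'$ with probability
\[
Q_a(s,s')=\Prob\bigl(\phi_a(s)=s'\mid h_a,\ s\in X_a\bigr).
\]
If $\mu'_a(s)=0$, or if the history has probability zero, he gives up: from then on he stands still and has no state.
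Every transition he makes is one that a token makes, in the same round, for some route. Hence his moves are legal.

Let $p$ be the probability that his state in round $T+1$ belongs to $X_{T+1}$.
In that event he stops the route. For if he is running, then he stands on $y\in P_{T+1}$.
Otherwise he is parked since some round $b$ on a vertex of $Z_b$. He has then occupied this vertex in all of the rounds $b,\dots,T+1$, and (i) applies.
Fixing all his random choices in advance gives a plan, so some plan succeeds with probability at least $p$.

It remains to bound $p$.
Let $\nu_a(s)$ be the probability, given the route, that the cop is in state $s$ in round $a$. This is a function of $h_{a-1}$.
Since $\phi_a$ is a bijection,
\begin{equation}\label{transport}
\mu_{a+1}(s')=\sum_s\mu'_a(s)Q_a(s,s'),\qquad
\nu_{a+1}(s')=\sum_s\nu_a(s)Q_a(s,s'),
\end{equation}
where both sums are over the states with $\mu'_a(s)>0$.
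As $\mu'_a(s)>0$ implies $\mu_a(s)>0$, induction shows that $\nu_a(s)>0$ whenever $\mu_a(s)>0$. So we may define
\[
K_a=\E\sum_s\mu_a(s)\log\frac{\mu_a(s)}{\nu_a(s)},
\]
and we have $K_1=M\log M$.
Apply the log-sum inequality to \eqref{transport} for each $s'$, and sum over $s'$. This gives
\[
K_{a+1}\leq\E\sum_s\mu'_a(s)\log\frac{\mu'_a(s)}{\nu_a(s)}
=K_a+\sum_s\E\bigl[\eta(\mu_a(s))-\eta(\mu'_a(s))\bigr].
\]
The equality holds because $\nu_a(s)$ is a function of $h_{a-1}$ and $\E[\mu'_a(s)\mid h_{a-1}]=\mu_a(s)$.
Therefore $K_{T+1}\leq M\log M+J$.

On the other hand, $h_T$ is the whole route, so $\mu_{T+1}$ is the indicator function of $X_{T+1}$.
The log-sum inequality, taken over all pairs $(w,s)$ with $\Prob(w)>0$ and $s\in X_{T+1}$, gives
\[
K_{T+1}=\sum_w\sum_{s\in X_{T+1}}\Prob(w)\log\frac{\Prob(w)}{\Prob(w)\nu_{T+1}(s)}\geq M\log\frac Mp.
\]
Hence $M\log(1/p)\leq J$.
\end{proof}

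\noindent\textbf{Claim 2.}
$J\leq\rho\log n+\lambda\log(en/\lambda)+(tT+1-\lambda)\log(tT)+(t+2)T$.

\begin{proof}
We split the sum \eqref{cost} according to the label of $s$.

For $a<b$, exactly one state of $X_a$ is labelled ``due in round $b$'', and its vertex is $Y=g_y(b-a)$.
So in round $a$ this label contributes $H(Y\mid h_{a-1})-H(Y\mid h_a)$, the mutual information of $Y$ and $h_a$ given $h_{a-1}$.
This is zero if $b-a\geq\rho$, since then $Y=o$.
In any case it is at most $H(y\mid h_{a-1})-H(y\mid h_a)$, since $Y$ is a function of $y$.
Thus these labels together contribute at most
\[
\rho\sum_{a=1}^T\bigl(H(y\mid h_{a-1})-H(y\mid h_a)\bigr)\leq\rho\log n.
\]

Next let $s$ be a running state.
The function $\psi(z)=\eta(z)+z$ is nonnegative, increasing and concave on $[0,1]$.
We have $\E\mu_a(s)=\E\mu'_a(s)$, and $\mu'_a(s)\geq\mu_{a+1}(s)$ because $S_a\supseteq S_{a+1}$. Hence
\[
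\E\bigl[\eta(\mu_a(s))-\eta(\mu'_a(s))\bigr]
\leq\E\bigl[\psi(\mu_a(s))-\psi(\mu_{a+1}(s))\bigr],
\]
and the sum of these terms over $a$ is at most $\psi(\mu_1(s))$.
There are at most $n$ running states, and their values $\mu_1(s)$ add up to $\lambda$.
By concavity they contribute at most $n\psi(\lambda/n)=\lambda\log(en/\lambda)$.

Finally consider the label ``parked since round $b$''.
The set of vertices carrying this label is $Z_b$ in every round after $b$, so the sum over $a$ telescopes.
The label therefore contributes at most $\E\sum_v\eta(z_v)$, where $z_v=\Prob(v\in Z_b\mid h_b)$.
Condition on $h_b$, which determines $P_b$.
Since $\eta\leq1$, the vertices of $P_b$ contribute at most $t+1$.
By (ii), at most $tT$ other vertices have $z_v>0$.
Their values add up to $q_b=\E\bigl[\,|Z_b\setminus P_b|\bigm| h_b\bigr]$, so by concavity they contribute at most
\[
q_b\log(tT)+\eta(q_b)\leq q_b\log(tT)+1.
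\]
By (iii) we have $\sum_b\E q_b\leq tT+1-\lambda$, and summing over $1\leq b\leq T$ completes the proof.
\end{proof}

To combine the claims, put $A=\frac1{t+1}\log(n/T)$.
The assumption $T\leq n^{1/(t+2)}$ says precisely that $\log T\leq A$.
Using $\lambda\log(eT/\lambda)\leq T$ and $1\leq\lambda\leq tT+1$, we get
\begin{align*}
\lambda\log(en/\lambda)&\leq(t+1)\lambda A+T,\\
(tT+1-\lambda)\log(tT)&\leq(tT+1-\lambda)A+tT\log t.
\end{align*}
Moreover $A\leq\rho\log n\leq T\leq M$. So Claim~2 gives
\[
J\leq\bigl((t+1)\lambda+tT-\lambda\bigr)A+O(T)\leq\bigl(tA+O(1)\bigr)M.
\]
By Claim~1, some plan succeeds with probability $\Omega(e^{-tA})=\Omega\bigl((T/n)^{t/(t+1)}\bigr)$.
\end{proof}

We pass from one cop to a team by the greedy argument of~\cite{Erde}.

\begin{corollary}\label{radius}
Let $n\geq3$ and $\rho$ be positive integers with $2\rho\log n\leq n^{1/(t+2)}$.
If $G$ is a connected graph with at most $n$ vertices and radius at most $\rho$, then
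\[
c_t(G)=O\bigl(n^{\frac t{t+1}}(\rho\log n)^{\frac1{t+1}}\log n\bigr).
\]
\end{corollary}

\begin{proof}
Let $T=\lceil\rho\log n\rceil\leq2\rho\log n$.
By Lemma~\ref{onecop}, applied to uniform distributions, there is a $p=\Omega((T/n)^{t/(t+1)})$ such that in every nonempty set of routes, a proportion at least $p$ is stopped by a single plan.
Choose plans one at a time, always applying this to the routes that have not yet been stopped.
There are at most $n^{tT+1}$ routes, so after $k$ choices at most $n^{tT+1}e^{-pk}$ remain.
Thus none remains for some
\[
k=O(p^{-1}T\log n)=O\bigl(n^{\frac t{t+1}}T^{\frac1{t+1}}\log n\bigr).
\]
Let one cop follow each of these plans.
Since every route is stopped, the robber is caught by round $T+1$, however she reacts to the cops.
\end{proof}

In the classical game one reduces to graphs of small radius by guarding shortest paths, but a single cop cannot guard a long path against a fast robber.
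Like Frieze, Krivelevich, and Loh~\cite{FKL}, we place stationary cops on sparse cuts instead.
The cuts come from the standard ball-growing argument (see Awerbuch~\cite{Aw}).

\begin{lemma}\label{balls}
Let $0<\varepsilon\leq1$. Every $n$-vertex graph $G$ has a set $W$ of at most $\varepsilon n$ vertices such that each component of $G-W$ has radius at most $2\varepsilon^{-1}\log n$.
\end{lemma}

\begin{proof}
Choose a vertex, let $B_r$ be the ball of radius $r$ around it, and take the least $r\geq0$ with $|B_{r+1}|\leq(1+\varepsilon)|B_r|$.
Then $(1+\varepsilon)^r\leq n$, so $r\leq2\varepsilon^{-1}\log n$.
Add $B_{r+1}\setminus B_r$ to $W$, delete $B_{r+1}$, and repeat in the remaining graph until no vertex is left.
The sets $B_r$ so obtained induce the components of $G-W$, and each accounts for at most $\varepsilon|B_r|$ vertices of $W$.
\end{proof}

\begin{theorem}\label{main}
Fix a speed $t\geq1$, and let $G$ be a connected graph on $n\geq 3$ vertices.

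(a) We have $c_t(G)=O\bigl(n^{(t+1)/(t+2)}\log^2n\bigr)$.

(b) If $G$ has diameter $n^{o(1)}$, then $c_t(G)\leq n^{t/(t+1)+o(1)}$.
\end{theorem}

\begin{proof}
(a) Let
\[
\rho=\Bigl\lfloor\frac{n^{1/(t+2)}}{2\log n}\Bigr\rfloor\qquad\text{and}\qquad\varepsilon=\frac{2\log n}{\rho}.
\]
We may assume that $n$ is large enough that $\rho\geq1$ and $\varepsilon\leq1$.
Keep one cop permanently on each vertex of the set $W$ given by Lemma~\ref{balls}.
This uses at most $\varepsilon n=O(n^{(t+1)/(t+2)}\log^2n)$ cops, and confines the robber to one component $G'$ of $G-W$.
Since $G'$ has radius at most $\rho$, Corollary~\ref{radius} gives
\[
c_t(G')=O\bigl(n^{\frac t{t+1}+\frac1{(t+1)(t+2)}}\log n\bigr)=O\bigl(n^{\frac{t+1}{t+2}}\log n\bigr),
\]
whichever component she chooses.
A second team of this size starts anywhere, walks to the initial positions of a winning strategy in $G'$, and then plays that strategy.

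(b) This is Corollary~\ref{radius} with $\rho=n^{o(1)}$.
\end{proof}

\section{A lower bound for digraphs}
The game can also be played on a strongly connected digraph, where all moves must follow the directions of the arcs (see~\cite{FKL}).
The running tokens of Lemma~\ref{onecop} traverse the robber's edges in reverse, so the proof above does not apply.
In fact no bound of the form $n^{1-\varepsilon}$ holds, even for speed two and logarithmic diameter.

The \emph{de Bruijn digraph} $B(D)$ has as its vertices the binary words of length $D$. A step along an arc deletes the first letter of a word and appends an arbitrary letter.
It is strongly connected and has diameter $D$.
We use a weight function in the style of Erd\H{o}s and Selfridge~\cite{ES}, similar to the one used by Miller~\cite{Miller} to avoid a fixed list of words.

\begin{theorem}\label{directed}
Let $D\geq3$ and $n=2^D$. On $B(D)$, a robber of speed two can evade any $k\leq n/(11D^2)$ cops forever.
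\end{theorem}

\begin{proof}
Let $m=D-2$ and $\beta=2(1-1/D)$. Then $\beta^m\geq n/(4e)>n/11$, so $kD\beta^{-m}\leq1/D$.
The robber will append exactly two letters in each round.
At any moment, let $r\in\{0,1,2\}$ be the number of steps she has taken since the cops' last turn.

A \emph{threat} consists of a cop and a pair of integers $(i,j)$ with
\[
1\leq i\leq m,\qquad j\geq0,\qquad i+2j\leq D+r,
\]
such that letters $j+1,\dots,j+i$ of the cop's word are the last $i$ letters of the robber's word.
The inequalities imply $i+j\leq D$, so these letters exist, and there are at most $D$ choices of $j$ for each $i$.
Give this threat weight $\beta^{i-m}$, and let $\Phi$ be the total weight of all threats.
We show that the robber can maintain $\Phi<1$.

The cops' turn changes $r$ from 2 to 0.
If a cop has a threat $(i,j)$ after this turn, then before it he had the threat $(i,j)$ if he stayed put, and $(i,j+1)$ if he moved.
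Hence $\Phi$ does not increase.

Now suppose that $\Phi<1$ and the robber appends a uniformly random letter.
A resulting threat $(i,j)$ with $i\geq2$ requires an earlier threat $(i-1,j)$ of the same cop, and requires the new letter to take one particular value.
There are also at most $kD$ candidates with $i=1$, each of which becomes a threat with probability $1/2$.
So the expected new weight is at most
\[
\frac\beta2\bigl(\Phi+kD\beta^{-m}\bigr)<\Bigl(1-\frac1D\Bigr)\Bigl(1+\frac1D\Bigr)<1,
\]
and she can choose a letter that keeps $\Phi<1$.

After the cops are placed, a uniformly random word (with $r=0$) has expected weight at most
$kD\sum_{i=1}^m2^{-i}\beta^{i-m}\leq m/D<1$.
The robber picks a word with $\Phi<1$, makes two imaginary moves from it against motionless cops, and starts the real game on the vertex she reaches.

Suppose that in the real game she shares a vertex $v$ with a cop.
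Consider the step that brought her to $v$, and look at the moment just after the corresponding step of her previous move.
At that moment $r\in\{1,2\}$, and her last $m$ letters were the first $m$ letters of $v$.
Between that moment and the meeting the cops had at most $r$ turns, so this cop moved along $j\leq r$ arcs.
His letters $j+1,\dots,j+m$ were therefore also the first $m$ letters of $v$.
As $m+2j\leq D+r$, he had a threat $(m,j)$ of weight 1, contradicting $\Phi<1$.
Hence all her moves are legal and she is never caught.
\end{proof}

\section{Concluding remarks}
Theorem~\ref{main} and the lower bound of Alon and Mehrabian~\cite{AM} show that for every fixed $t$,
\[
n^{1-\frac1{t+1}-o(1)}\leq f_t(n)\leq n^{1-\frac1{t+2}+o(1)}.
\]
In particular, increasing the speed by two always increases the maximum cop number by a power of $n$.
Also, if $t$ is allowed to depend on $n$, then $f_t(n)=n^{1-o(1)}$ holds if and only if $t\to\infty$.

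The construction in~\cite{AM} is based on connected Cayley graphs of the groups $\mathbb Z_2^m$, and such a graph on $n$ vertices has diameter at most $\log_2n$.
So the exponent in Theorem~\ref{main}(b) is best possible.

For graphs of arbitrary diameter we have not determined the exponent, and our results do not decide Mehrabian's conjecture.
Corollary~\ref{radius} does restrict where to look: for fixed $\delta>0$, an $n$-vertex graph with cop number at least $n^{t/(t+1)+\delta}$ must have diameter at least a fixed power of $n$.

\medskip
\noindent\textbf{Question.}
For fixed $t\geq2$, does $\log f_t(n)/\log n$ converge, and if so, where in the interval $\bigl[\frac t{t+1},\frac{t+1}{t+2}\bigr]$ does its limit lie?

\end{document}
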